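\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Cons}[equation]{Construction}
\setlist[enumerate]{label=(\alph*)}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Quo}{Im}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\hsupp}{hsupp}
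\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\colim}{colim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bB}{\mathbf B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\unit}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Global spectra at finite height]{The Balmer spectrum of global spectra\\ at finite chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a thick subcategory theorem for the global stable homotopy category. For every multiplicative global family of finite nilpotent groups, such as the finite abelian groups or the finite $p$-groups, we determine the primes of finite chromatic height in the category of compact $p$-local global spectra, the inclusions between them, and the topology. This classifies all thick ideals that contain a nonzero finite spectrum. A prime is given by a height and a profinite group, and lowering the height by one extends the group by a copy of $\Z_p$. For the family of all finite groups, the same rule describes the spectrum locally at every finitely generated profinite group. Neither hypothesis of the classification can be dropped: membership in a thick ideal is undecidable as soon as the family contains a non-nilpotent group, and at infinite height there are primes that geometric fixed points do not see.
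\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Barrero, Barthel, Pol, Strickland and Williamson \cite{BBPSWa,BBPSWb} began the tensor-triangular geometry of global homotopy theory with the rational case. This paper carries it to all finite chromatic heights.

\subsection*{Overview and main results}

We fix a prime $p$ and localize all spectra at $p$. A \emph{family} will always be a multiplicative global family: a class $\cF$ of finite groups closed under subgroups, quotients and finite products. We call it \emph{nilpotent} if all its members are. Let $\Sp_\cF$ be Schwede's category of $\cF$-global spectra \cite{Sch}, and put
\[
\cK=\Sp_\cF^c,\qquad \cK_n=(L_n^f\Sp_\cF)^c\quad(0\le n<\infty).
\]
These are tt-categories, and they are not rigid unless $\cF$ is trivial. The Balmer spectrum $\Spc(\cK_n)$ is the open subspace of $\Spc(\cK)$ formed by the primes of height at most $n$. The thick ideals of $\cK_n$ correspond to those of $\cK$ that contain a finite spectrum of type $n+1$.

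The category $\cK_0$ consists of the perfect complexes of rational global representations. In \cite{BBPSWb} its spectrum is computed for elementary abelian groups, along with analogues for groups of bounded rank, and the case of all finite abelian groups is posed as a goal. Further results in characteristic zero are due to Xu \cite{Xua,Xub}. We know of no earlier computation at positive height for a nontrivial family.

\subsubsection*{The thick subcategory theorem}
The \emph{homological support} of $X\in\cK_n$ is
\[
\hsupp(X)=\{(G,m)\mid G\in\cF,\ 0\le m\le n,\ K(m)_*\Phi^GX\ne0\}.
\]
We write $\langle Y\rangle$ for the thick ideal generated by $Y$.

\begin{thmx}\label{A}
For a family $\cF$ and an integer $n\ge0$, the following are equivalent:
\begin{enumerate}
\item $\cF$ is nilpotent;
\item for all $X,Y\in\cK_n$, we have $X\in\langle Y\rangle$ if and only if $\hsupp(X)\subseteq\hsupp(Y)$.
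\end{enumerate}
\end{thmx}

\subsubsection*{The spectrum for nilpotent families}
Every profinite group $\Gamma$, finitely generated or not, gives primes
\[
\fp(\Gamma,m)=\{X\mid K(m)_*\Phi^\Gamma X=0\},\qquad \Phi^\Gamma X=\colim_N\Phi^{\Gamma/N}X,
\]
where $N$ runs over the open normal subgroups. Let $\Quo\Gamma$ be the set of isomorphism classes of finite quotients of $\Gamma$, and let $\Gamma^\cF$ be the maximal pro-$\cF$ quotient. For pro-$\cF$ groups, the sets $\Quo\Gamma$ are exactly the \emph{directed down-sets} of $\cF$: the nonempty quotient-closed sets in which any two members are quotients of a third. They form a space $\Dir(\cF)\subseteq\{0,1\}^{\pi_0\cF}$, with the product topology.

Write a pronilpotent group as $\Gamma=A\times U$, where $A$ is the product of the finitely generated Sylow subgroups and $U$ is the product of the others. We write $\Gamma'\preceq\Gamma$ if $\Gamma'\cong A\times U'$ with $\Quo U'\subseteq\Quo U$. Consider two \emph{moves}:
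\begin{itemize}
\item[(Q)] replace $(\Gamma,m)$ by $(\Gamma',m)$, where $\Gamma'\preceq\Gamma$;
\item[(E)] if $m\ge1$, replace $(\Gamma,m)$ by $((\Gamma\rtimes\Z_p)^\cF,m-1)$, for any continuous action of $\Z_p$ on $\Gamma$.
\end{itemize}
Our main result is the following.

\begin{thmx}\label{B}
Let $\cF$ be a nilpotent family and let $n\ge0$.
\begin{enumerate}
\item The rule $(\Quo\Gamma,m)\mapsto\fp(\Gamma,m)$, for pro-$\cF$ groups $\Gamma$, defines a bijection
\[
\Dir(\cF)\times\{0,\dots,n\}\longrightarrow\Spc(\cK_n).
\]
It is a homeomorphism for the constructible topology on the target.
\item The primes containing $\fp(\Gamma,m)$ are exactly those reached from $(\Gamma,m)$ by a finite sequence of moves.
\item The thick ideals of $\cK_n$ correspond bijectively, through their vanishing loci, to the closed subsets of $\Dir(\cF)\times\{0,\dots,n\}$ that are stable under both moves. The finitely generated ideals correspond to those subsets which are also open.
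\end{enumerate}
\end{thmx}

Parts (a) and (b) determine the Balmer topology. For the trivial family we recover the theorem of Hopkins and Smith \cite{HS}.

\subsubsection*{The family of all finite groups}
Without nilpotence, the local structure at a finitely generated group is still governed by the move (E).

\begin{thmx}\label{C}
Let $\cF$ be any family and let $\Gamma$ be a finitely generated pro-$\cF$ group. The primes of $\cK$ containing $\fp(\Gamma,n)$ are exactly those reached from $(\Gamma,n)$ by a finite sequence of moves \textup{(E)}.
\end{thmx}

For instance, suppose that the underlying spectrum of a compact global spectrum $X$ is $K(n)$-acyclic. Then $\Phi^\Delta X$ is $K(m)$-acyclic whenever $\Delta$ is an iterated extension of $n-m$ copies of $\Z_p$, and there is no other prime in which $X$ is forced to lie. On the other hand, no effective description of the whole spectrum exists, even rationally.

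\begin{thmx}\label{D}
If $\cF$ is not nilpotent, then no algorithm decides whether a given perfect complex of rational global representations generates $\cK_0$ as a thick ideal.
\end{thmx}

We do not classify the primes of infinite height. Proposition~\ref{infinite} shows that they require invariants beyond the Morava $K$-theories of geometric fixed points.

\subsection*{Interlude: a single finite group}
For a finite group $G$, Balmer and Sanders \cite{BS} showed that the primes of $\Sp_G^c$ are given by a subgroup and a height. The inclusions were found for abelian groups in \cite{BHNNNS} and for some further $2$-groups by Kuhn and Lloyd \cite{KL}. The general case was settled very recently by Burklund, Hausmann, Levy and Meier \cite{BHLM}; see also \cite{OAI}. The answer is that lowering the height by one \emph{allows} the subgroup to grow by a cyclic $p$-group. In the global category the group is \emph{forced} to grow, by as much of $\Z_p$ as the family can see. Our proofs do not use these computations.

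\subsection*{Methodology}
We first identify the monochromatic layer of $\Sp_\cF$ with global representations valued in $T(n)$-local spectra. Its primes are found by a growth argument. This is modelled on the torsion-free classes of \cite{BBPSWa}, which build on \cite{PS}. We need a version that works inside an arbitrary directed down-set and without a homological grading, and we obtain it by twisting a surjection with homomorphisms to the centre. This is where nilpotent groups enter.

The move (E) comes from transchromatic character theory \cite{HKR,Sta}. The use of characters to prove a Smith theorem follows Kuhn \cite{Kuhb}.

The main step is to show that there are no further inclusions. We prove that $\Phi^GX$ becomes compact, as a $T(n)$-local spectrum with an action of $\Aut(BG)$, if $X$ vanishes at all the points $(G\rtimes\Z_p,n-1)$. It can then be coned off without changing $X$ at lower heights. Character theory only gives this compactness $K(n)$-locally, and the telescope conjecture is false \cite{BHLS}. Appendix~\ref{app} bridges the gap by combining the slow growth of the skeleta of $MU$ with Jeff Smith's idempotents, used as in \cite{KL}.

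\subsection*{Phenomenology}
We spell out Theorem~\ref{B} in two cases.

\subsubsection*{Elementary abelian $p$-groups}
A directed down-set is given by a rank $0\le r\le\infty$. For finite $r$, the move (E) replaces $r$ by one more than the number of Jordan blocks of a unipotent $r\times r$ matrix. Hence $\fp(r,n)\subsetneq\fp(s,m)$ holds for finite $r$ if and only if
\[
m<n\qquad\text{and}\qquad \min(2,r+n-m)\le s\le r+n-m.
\]
The prime $\fp(\infty,n)$ is contained in every prime of height at most $n$. For $n=0$ this is the spectrum of derived VI-modules found in \cite{BBPSWb}.

\subsubsection*{Abelian $p$-groups}
Here $\Dir(\cF)$ is the space of sequences $\infty\ge v_1\ge v_2\ge\dots\ge0$, with $v$ corresponding to $\prod_i\Z_p/p^{v_i}$ and $p^\infty=0$. At a fixed height, $\fp(v,n)\subsetneq\fp(w,n)$ holds if and only if $w\le v$, $w\neq v$, and no $v_i$ is zero. Across heights, the primes strictly containing $\fp(1,2)$, for example, are
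\[
\fp(\Z_p,1)\qquad\text{and}\qquad\fp(\Z_p\times\Z_p/p^a,0),\quad 1\le a\le\infty.
\]
The move (Q) treats the Sylow subgroups independently. So the rational spectrum for all finite abelian groups is the product, over all primes $q$, of the spectra for abelian $q$-groups. This answers a question raised in \cite{BBPSWb}.

\subsection*{Notation and terminology}
\begin{itemize}
\item $\cG$ is the family of all finite groups. We write $G\gg H$ if $H$ is a quotient of $G$. A \emph{down-set} is a subset of $\pi_0\cF$ closed under quotients.
\item Homomorphisms and actions of profinite groups are continuous. The intersection of the open normal subgroups of index at most $d$ in $\Gamma$ is denoted by $\Gamma_d$. We call $\Gamma$ \emph{small} if every $\Gamma_d$ is open. Finitely generated profinite groups are small.
\item $V_n$ is a finite spectrum of type $n$, and $T(n)=L_n^fV_n$. We take $K(0)=T(0)=H\Q$. A prime has \emph{height} $n$ if it contains $V_{n+1}$ but not $V_n$.
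\item We identify the primes of $\cK_n$ with their preimages in $\cK$, as in \cite{Bal}. Mapping spectra are written $\map(Y,Z)$ or $Z^Y$.
\end{itemize}

\part{Primes of a fixed height}

This part reduces the study of a single height to a functor category, and then classifies its primes when the family is nilpotent.

\section{Global spectra and profinite fixed points}

We start with the facts about global spectra on which everything else rests.

\begin{Rec}\label{global}
See \cite[Chapter 4]{Sch}, \cite{LNP} and \cite[Section 3 and Appendix A]{BBPSWb}.
\begin{enumerate}
\item For $G\in\cF$, the restriction $\res_G\colon\Sp_\cF\to\Sp_G$ preserves colimits. It has a left adjoint $L_G$, which sends the suspension spectrum of a $G$-space to that of its global quotient. The objects $\bB G=L_G\unit$ are compact generators, and $\bB G\otimes\bB H\simeq\bB(G\times H)$. They generate a copy of $\Sp_\cF$ inside $\Sp_\cG$, so an $\cF$-global spectrum can be restricted to any finite group.
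\item Let $\Epi_\cF$ be the $\infty$-category of groups in $\cF$ in which $\Epi(G,H)\subseteq\Map(BG,BH)$ consists of the components of the surjections. The category of objects under $G$ is the poset of normal subgroups of $G$. Geometric fixed points give a conservative, colimit preserving, symmetric monoidal functor
\[
\Phi\colon\Sp_\cF\to\Fun(\Epi_\cF^\op,\Sp),
\]
which commutes with forming suspension spectra. In particular $\Phi^G\bB H\simeq\Sigma^\infty_+\Map(BG,BH)$.
\item The full subcategory on $G$ is the space $\cB_G=B\Aut(BG)$. It has $\pi_1=\Out(G)$, its $\pi_2$ is the centre of $G$, and it has no higher homotopy. A map $BQ\to\cB_G$ is the same as an extension $G\to\widetilde G\to Q$. The resulting action of $Q$ on $\Phi^GX$ is the Weyl group action coming from $\res_{\widetilde G}X$.
\end{enumerate}
\end{Rec}

Each $\Phi^\Gamma$ is symmetric monoidal, so $\fp(\Gamma,n)$ is a prime of height $n$. An object of $\cK$ or $\cK_n$ has \emph{degree at most $d$} if it lies in the thick subcategory generated by the $\bB H$ with $H\in\cF$ and $|H|\le d$. Every object has finite degree.

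\begin{Lem}\label{degree}
Let $X$ have degree at most $d$, and let $N\le\Gamma_d$ be a closed normal subgroup of a profinite group $\Gamma$. Then the maps $\Phi^{\Gamma/N}X\to\Phi^\Gamma X$ and $\Phi^{\Gamma^\cF}X\to\Phi^\Gamma X$ are equivalences. In particular $\fp(\Gamma,n)=\fp(\Gamma^\cF,n)$.
\end{Lem}

\begin{proof}
It is enough to treat $X=\bB H$. Then $\Phi^\Gamma X$ is the suspension spectrum of the groupoid of homomorphisms $\Gamma\to H$, and each of these factors through both quotients.
\end{proof}

\section{Monochromatic global spectra}

Here we prove a chromatic version of the algebraic model of \cite[Section 3]{BBPSWb}. Fix $n$, and abbreviate $T=T(n)$ and $K=K(n)$.

\begin{Rec}\label{chromatic}\leavevmode
\begin{enumerate}
\item By the nilpotence theorem \cite{DHS,HS}, an $MU$-acyclic ring spectrum is zero, and a $K(m)$-acyclic ring spectrum is $T(m)$-acyclic. Applying this to $Y\otimes Y^\vee$ shows that a dualizable $T$-local spectrum $Y$ with $K_*Y=0$ is zero.
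\item For a map $f$ of $\pi$-finite spaces we have $f_!\simeq f_*$ on local systems of $T$-local spectra, and likewise for $K$-local modules over Morava $E$-theory \cite{Kuha,HL,CSY}. In particular $\pi$-finite spaces are $T$-locally dualizable. It follows that for $\pi$-finite $\cB$, the compact objects of $\Fun(\cB,\Sp_T)$ form the thick ideal generated by the constant system $T$ inside the dualizable objects.
\end{enumerate}
\end{Rec}

Put
\[
\cD_n=\Fun(\Epi_\cF^\op,\Sp_T),\qquad \Phi_nX=L_T\Phi X,\qquad e_G=L_T\Sigma^\infty_+\Epi(-,G).
\]
The objects $T\otimes e_G$ are compact generators of $\cD_n$.

\begin{Prop}\label{layer}
The functor $\Phi_n\colon L_n^f\Sp_\cF\to\cD_n$ has a fully faithful left adjoint $j$, whose image is the localizing ideal generated by $T$. The functor $j$ preserves compact objects and tensor products, and $j(T\otimes\Phi_nX)\simeq V_n\otimes X$.
\end{Prop}

\begin{proof}
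We claim that $T\otimes\widetilde E\mathcal P$ is compact in $L_n^f\Sp_G$ for every set $\mathcal P$ of subgroups of $G$ closed under subconjugacy. This is clear for $\mathcal P=\varnothing$. If $\mathcal P'$ is obtained by adding one conjugacy class $(H)$, with Weyl group $W$, there is a cofibre sequence
\[
(G/H_+\otimes\widetilde E\mathcal P)_{hW}\to\widetilde E\mathcal P\to\widetilde E\mathcal P'.
\]
By Recollection~\ref{chromatic}(b), the spectrum $T$ with trivial $W$-action lies in the thick subcategory generated by $T\otimes W_+$. So after tensoring with $T$, the first term lies in the thick subcategory generated by $T\otimes G/H_+\otimes\widetilde E\mathcal P$. The claim follows by induction.

Now let $\mathcal P$ consist of the proper subgroups, and put $Y=T\otimes\widetilde E\mathcal P$. This object is compact and hence dualizable, and its dual vanishes on proper subgroups. For $L_n^f$-local $X$ we therefore have
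\[
\map(L_GY,X)\simeq(Y^\vee\otimes\res_GX)^G\simeq\Phi^G(Y^\vee\otimes\res_GX)\simeq\map(T,\Phi^GX).
\]
The global quotient of $E\mathcal P$ sends $H$ to the non-surjective components of $\Map(BH,BG)$. Hence $\Phi_nL_GY\simeq T\otimes e_G$, with the unit of the adjunction corresponding to the identity of $G$. The display thus says that $\Phi_n$ is fully faithful on maps out of $L_GY$.

As $\Phi$ is conservative, the compact objects $L_GY$ generate the localizing ideal of $T$. So $\Phi_n$ restricts to an equivalence from this ideal onto $\cD_n$, and the inverse $j$ is left adjoint to $\Phi_n$. The remaining claims hold because $\Phi_n$ preserves colimits and tensor products.
\end{proof}

For a thick ideal $\cJ\subseteq\cK_n$, let $\cL(\cJ)\subseteq\cD_n$ be the localizing subcategory generated by the compact objects $Z$ with $jZ\in\cJ$. It is an ideal, and by \cite{Nee} it contains no other compact objects. The objects $Y$ and $T\otimes Y$ always generate the same localizing subcategory of $\cD_n$. So for $X\in\cK_n$ we have
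\begin{equation}\label{member}
\Phi_nX\in\cL(\cJ)\iff V_n\otimes X\in\cJ.
\end{equation}
If $\cJ$ is a prime of height $n$, the right side just says that $X\in\cJ$.

\begin{Lem}\label{nil}
Let $\cL\subseteq\cD_n$ be a localizing ideal generated by compact objects, and suppose that $T\otimes Y$ is compact. If $K\otimes Y\in\cL$, then $Y\in\cL$.
\end{Lem}

\begin{proof}
The object $T\otimes Y$ remains compact in $\cD_n/\cL$. Its endomorphism ring there is $T$-local, and it is $K$-acyclic by assumption. So it is zero.
\end{proof}

For a down-set $D$ and $G\in D$, write $D_{/G}$ for the slice of $\Epi_D$ over $G$.

\begin{Lem}\label{functors}\leavevmode
\begin{enumerate}
\item The functors vanishing on a down-set $D$ form the localizing subcategory generated by the $e_G$ with $G\notin D$. If a localizing subcategory contains them, then membership in it depends only on the restriction to $D$.
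\item If $G\gg H$, then $e_G$ is a retract of $e_G\otimes e_H$.
\item On $D$, the functor $Y\otimes e_G$ is the left Kan extension of the restriction of $Y$ to $D_{/G}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Left Kan extension from the complement of $D$ is extension by zero, and restriction to $D$ is the associated Verdier quotient. This gives (a). For (b), a surjection defines a section of $\Epi(-,G)\times\Epi(-,H)\to\Epi(-,G)$. For (c), the Kan extension is computed on the fibres $\Epi(H,G)$ of the slice.
\end{proof}

\section{Growth in directed down-sets}

The aim of this section is to show that, far enough out in a suitable down-set, a compact object either vanishes or has a constant summand.

\begin{Def}
A profinite group is \emph{admissible} if it is a product $\Gamma=A\times U$ of groups of coprime orders, where $A$ is small, $U$ is pronilpotent, and no nontrivial Sylow subgroup of $U$ is finitely generated. We write $\Gamma'\preceq\Gamma$ if $\Gamma'\cong A\times U'$ with $\Quo U'\subseteq\Quo U$.
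\end{Def}

The decomposition is unique, because a prime $q$ divides the order of $U$ exactly when $\Hom(\Gamma,C_q)$ is infinite. Small groups and pronilpotent groups are admissible, and so is every $\Gamma'\preceq\Gamma$. We shall often use the following observation:
\begin{equation}\label{unique}
\text{if } A'\in\Quo A,\text{ then every surjection } A'\to A/A_d \text{ has kernel } A'_d.
\end{equation}
Indeed, the surjection factors through $A'/A'_d$, which is itself a quotient of the finite group $A/A_d$.

Fix an $\mathbb E_1$-structure on $K$, and let $Y$ be a functor from $\Epi_D^\op$ to $K$-modules. We say that $Y$ \emph{splits over} $G$ if its restriction to $D_{/G}$ has a shift of the constant functor $K$ as a retract. For a set $\cN$ of normal subgroups of $G$ that is closed under enlargement, put
\[
Y_\cN=\colim_{N\in\cN}Y(G/N),\qquad \gr Y(G)=\operatorname{cofib}(Y_{\{N\ne1\}}\to Y(G)).
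\]
If $N$ is minimal in $\cN$, then the cofibre of $Y_{\cN\setminus\{N\}}\to Y_\cN$ is $\gr Y(G/N)$. So $Y_\cN$ has a filtration with one layer $\gr Y(G/N)$ for each $N\in\cN$.

\begin{Prop}\label{growth}
Let $U$ be as above and $D=\Quo U$. Suppose that $Y$ is nonzero, that its values are finite dimensional over $K_*$, and that $\gr Y(G)=0$ when $|G|$ is large. Then $Y$ splits over some $G_0\in D$.
\end{Prop}

\begin{proof}
Choose $P\in D$ of largest order $m$ with $\gr Y(P)\neq0$. Let $Y'$ be the left Kan extension of the restriction of $Y$ to groups of order less than $m$, and let $Y''$ be the cofibre of $Y'\to Y$. By the filtration above, the structure maps give an equivalence
\[
\bigoplus_{|G/N|=m}Y''(G/N)\xrightarrow{\ \sim\ }Y''(G),\qquad\text{where } Y''(G/N)=\gr Y(G/N).
\]
On a slice $D_{/G_0}$, the presheaf of sets indexing this sum is a disjoint union of two subpresheaves, according to whether or not $N$ contains the kernel of $G\to G_0$. The first one contributes the constant functor $Y''(G_0)$, which is therefore a retract of $Y''$ on the slice.

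It now suffices to find $G_0$ such that $Y(G_0)\to Y''(G_0)$ is nonzero on homotopy groups. For then we can choose maps so that the composite
\[
\Sigma^aK\to Y(G_0)\to Y\to Y''\to Y''(G_0)\to\Sigma^aK
\]
of functors on the slice is the identity. If $P=1$, take $G_0=1$.

Otherwise let $S$ be the socle of $P$. Since $P$ is nilpotent, $S$ is central and of squarefree exponent. Given $r$, the hypothesis on $U$ provides $G_0\in D$ and a surjection $\alpha\colon G_0\to P$ such that $|\Hom(G_0,C_q)|\ge r$ for every prime $q$ dividing $|P|$. Consider the set of homomorphisms
\[
\Omega=\{\alpha\cdot\chi\mid\chi\in\Hom(G_0,S)\}.
\]
A maximal subgroup $M<P$ is normal of prime index. If $S\le M$, then no member of $\Omega$ lands in $M$. If not, then $S\to P/M$ is split surjective, so the proportion of members landing in $M$ is $1/|\Hom(G_0,P/M)|\le1/r$. Thus for large $r$ at least half of the members are surjective, and the set $\cN_0$ of their kernels satisfies
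\[
|\cN_0|\ge|\Omega|/(2|\Aut P|).
\]

Let $\cN_1$ consist of the normal subgroups of $G_0$ that strictly contain a member of $\cN_0$. Each of them is the kernel of a composite $G_0\to P\to P/N$, with the first map in $\Omega$ and $N\ne1$. As $N\cap S\neq1$, the number of such composites for a given $N$ is
\[
|\Omega|/|\Hom(G_0,N\cap S)|\le|\Omega|/r.
\]
Hence $\dim Y_{\cN_1}\le c|\Omega|/r$, where $c$ depends only on $Y$ and $P$. For large $r$ this is less than $|\cN_0|$. So the second map in the cofibre sequence
\[
Y_{\cN_1}\to Y_{\cN_0\cup\cN_1}\to\bigoplus_{N\in\cN_0}\gr Y(G_0/N)
\]
is nonzero on homotopy groups. Its target is a summand of $Y''(G_0)$, and the composite into $Y''(G_0)$ factors through $Y(G_0)$.
\end{proof}

\begin{Cor}\label{dichotomy}
Let $\Gamma$ be an admissible pro-$\cF$ group, let $D=\Quo\Gamma$, and let $X\in\cK_n$.
\begin{enumerate}
\item If $X\in\fp(\Gamma,n)$, then $K\otimes\Phi X$ vanishes on $D_{/G_0}$ for some $G_0\in D$. Moreover $X\in\fp(\Gamma',n)$ for all $\Gamma'\preceq\Gamma$.
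\item If $X\notin\fp(\Gamma,n)$, then the restriction of $K\otimes\Phi X$ to $D$ splits over some $G_0\in D$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $X$ have degree at most $d$, and put $\bar A=A/A_d$. By coprimality, $\Epi_D\simeq\Epi_{\Quo A}\times\Epi_{\Quo U}$. By \eqref{unique} and Lemma~\ref{degree}, the restriction of $K\otimes\Phi X$ to $D_{/\bar A}$ is pulled back from the functor $Y(G)=K\otimes\Phi^{\bar A\times G}X$ on $\Quo U$.

If $X=\bB H$, then $Y(G)$ is the $K$-homology of the finite groupoid of homomorphisms $\bar A\times G\to H$, and $\gr Y(G)$ is the summand of those that are injective on $G$. So in general $Y$ has finite dimensional values, and $\gr Y(G)=0$ for $|G|>d$.

If $Y=0$, we obtain both conclusions of (a), with $G_0=\bar A$. If $Y\ne0$, then $Y$ splits over some $G$, so $K\otimes\Phi X$ splits over $\bar A\times G$. In this case $X\notin\fp(\Gamma,n)$, because $K\otimes\Phi^\Gamma X$ is a filtered colimit of values on that slice.
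\end{proof}

\section{Primes and thick ideals}

We now attach a down-set to every prime and use it to prove the thick subcategory theorem. For a prime $\fq$ of height $n$, put
\[
D(\fq)=\{G\mid j(T\otimes e_G)\notin\fq\}=\{G\mid e_G\notin\cL(\fq)\}.
\]
For a pro-$\cF$ group $\Gamma$ we have $D(\fp(\Gamma,n))=\Quo\Gamma$, since the structure maps of $\Epi(-,G)$ are inclusions of components.

\begin{Prop}\label{primes}
For any family $\cF$ and any prime $\fq$ of height $n$, the set $D(\fq)$ is a directed down-set. If $D(\fq)=\Quo\Gamma$ with $\Gamma$ admissible, then $\fq=\fp(\Gamma,n)$.
\end{Prop}

\begin{proof}
Write $D=D(\fq)$ and $\cL=\cL(\fq)$. The set $D$ contains the trivial group, and it is a down-set by Lemma~\ref{functors}(b). So $\cL$ contains the functors vanishing on $D$. If $G,H\in D$, then $e_G\otimes e_H\notin\cL$ because $\fq$ is prime. This functor is therefore nonzero somewhere on $D$, which means that $D$ is directed.

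Let $X\in\cK_n$, and take $G_0$ from Corollary~\ref{dichotomy}. If $X\in\fp(\Gamma,n)$, then $K\otimes\Phi_nX\otimes e_{G_0}$ vanishes on $D$. Lemma~\ref{nil} gives $X\otimes j(T\otimes e_{G_0})\in\fq$, so $X\in\fq$.

If $X\notin\fp(\Gamma,n)$, then by Lemma~\ref{functors}(c) a shift of $K\otimes e_{G_0}$ is a retract of $K\otimes\Phi_nX\otimes e_{G_0}$ on $D$. We have $K\otimes e_{G_0}\notin\cL$ by Lemma~\ref{nil}, so $\Phi_nX\notin\cL$ and $X\notin\fq$.
\end{proof}

Since $\cK_n$ is not rigid, it is not automatic that its thick ideals are radical.

\begin{Prop}\label{radical}
If $\cF$ is nilpotent, then every thick ideal $\cJ$ of $\cK_n$ is radical.
\end{Prop}

\begin{proof}
Suppose that $X\otimes X\in\cJ$, and put $Y=\Phi_nX$. We first show that $Y\in\cL(\cJ)$.

For a down-set $D$, let $\cL_D$ be generated by $\cL(\cJ)$ and the functors vanishing on $D$. Assume that $Y\notin\cL(\cJ)$. As $T\otimes Y$ is compact, the condition $Y\notin\cL_D$ passes to intersections of chains of down-sets. We can thus choose a minimal $D$ with $Y\notin\cL_D$, and it is nonempty.

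For $G\in D$, let $u_G\to\unit$ be the subfunctor supported on the groups $H\gg G$. By minimality, $Y$ lies in the localizing subcategory generated by $\cL_D$ and the functors supported on these groups. Tensoring with $\unit/u_G$ kills the latter, so $Y\otimes u_G\to Y$ is invertible modulo $\cL_D$. This has two consequences. First, $u_G\otimes u_H$ cannot vanish on $D$ when $G,H\in D$, so $D$ is directed. Second, $Y\otimes e_G\notin\cL_D$, because $u_G$ lies in the localizing ideal generated by $e_G$, by Lemma~\ref{functors}.

The inverse limit of a cofinal tower in $D$ is a pronilpotent group $\Gamma$ with $\Quo\Gamma=D$. Take $G_0$ from Corollary~\ref{dichotomy}. In either case of that corollary, $K\otimes Y\otimes e_{G_0}$ is, on $D$, a retract of a shift of $K\otimes Y\otimes Y\otimes e_{G_0}$. It therefore lies in $\cL_D$, and Lemma~\ref{nil} gives $Y\otimes e_{G_0}\in\cL_D$. This is a contradiction.

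By \eqref{member} we get $V_n\otimes X\in\cJ$. The same argument applies to the image of $\cJ$ in $\cK_m$ for each $m\le n$, so $T(m)\otimes X$ lies in the localizing subcategory generated by $\cJ$. The spectra $T(0),\dots,T(n)$ generate $L_n^f\Sp$, so $X$ lies there too. As $X$ is compact, $X\in\cJ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(a)]
Every directed down-set of $\cF$ is $\Quo\Gamma$ for a pronilpotent group $\Gamma$. By Proposition~\ref{primes}, the map $\fq\mapsto D(\fq)$ is thus a bijection from the primes of height $m$ to $\Dir(\cF)$, with the stated inverse. These primes form a constructible set, and each condition $G\in D(\fq)$ is constructible. So the map is a continuous bijection from a compact space to a Hausdorff space.
\end{proof}

\begin{proof}[Proof that (a) implies (b) in Theorem~\ref{A}]
If $X\in\langle Y\rangle$, the inclusion of supports is clear. If $X\notin\langle Y\rangle$, then by Proposition~\ref{radical} and \cite[Lemma 4.2]{Bal} some prime $\fp(\Gamma,m)$ contains $Y$ but not $X$. Corollary~\ref{dichotomy} provides one group for $X$ and one for $Y$. Any $G\in\Quo\Gamma$ that surjects onto both satisfies $(G,m)\in\hsupp(X)\setminus\hsupp(Y)$.
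\end{proof}

\part{Changing the height}

This part determines how the layers fit together. The family $\cF$ is arbitrary unless we say otherwise.

\section{Characters of geometric fixed points}

In this section we produce the inclusions given by the move (E). Let $0\le t<n$, let $E$ be a Morava $E$-theory of height $n$, and put $\Lambda=\Z_p^{n-t}$ and $\Lambda_k=\Lambda/p^k$.

\begin{Rec}\label{characters}
Let $\underline E$ denote the Borel equivariant spectrum of $E$. The ring $\Phi^{\Lambda_k}\underline E$ is obtained from $E^{B\Lambda_k}$ by inverting the Euler classes of the nontrivial characters. Put $C_t=L_{K(t)}\colim_k\Phi^{\Lambda_k}\underline E$. Its $\pi_0$ is the completion of Stapleton's character ring at the ideal $(p,u_1,\dots,u_{t-1})$, read as zero for $t=0$. The results of \cite{HKR,Sta} give the following; see also \cite{Lur}.
\begin{enumerate}
\item For a finite groupoid $\mathcal W$, the $E$-module $E^{\mathcal W}$ is perfect. For large $k$, pullback along the evaluation map $B\Lambda_k\times\Map(B\Lambda_k,\mathcal W)\to\mathcal W$ induces an equivalence
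\[
C_t\otimes_EE^{\mathcal W}\xrightarrow{\ \sim\ }C_t^{\Map(B\Lambda_k,\mathcal W)}.
\]
\item A perfect $E$-module $M$ with $C_t\otimes_EM=0$ is $K(t)$-acyclic. This holds because $\pi_0C_t$ is flat over $\pi_0L_{K(t)}E$, and faithfully flat modulo the above ideal.
\end{enumerate}
\end{Rec}

Let $G\to\widetilde G\to Q$ be an extension of finite groups. For $\alpha\colon\Lambda\to Q$, put $G_\alpha=\widetilde G\times_Q\Lambda$, and let $Q_\alpha$ be the centralizer of the image of $\alpha$.

\begin{Thm}\label{formula}
For $X\in\cK_n$ there is an equivalence
\[
C_t\otimes_E\map\big((\Phi^GX)_{hQ},E\big)\simeq\prod_{[\alpha]}\map\big((\Phi^{G_\alpha}X)_{hQ_\alpha},C_t\big),
\]
where the product runs over the conjugacy classes of homomorphisms $\Lambda\to Q$, and $Q_\alpha$ acts by conjugation.
\end{Thm}

\begin{proof}
Take $k$ so large that every $\alpha$ factors through $\Lambda_k$. Let $\widehat G$ be the pullback of $\widetilde G$ along the multiplication map $\Lambda_k\times Q_\alpha\to Q$, and let $G_{\alpha,k}\le\widehat G$ be the preimage of $\Lambda_k$. The $G$-geometric fixed points of $\res_{\widehat G}X$ form a genuine $(\Lambda_k\times Q_\alpha)$-spectrum. Let $X_\alpha\in\Sp_{\Lambda_k}$ be its homotopy orbits under $Q_\alpha$. Then
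\[
(X_\alpha)_{h\Lambda_k}\simeq(\Phi^GX)_{h(\Lambda_k\times Q_\alpha)},\qquad \Phi^{\Lambda_k}X_\alpha\simeq(\Phi^{G_{\alpha,k}}X)_{hQ_\alpha}.
\]
By Recollection~\ref{global}(c), the first of these maps to $(\Phi^GX)_{hQ}$. We obtain $E$-linear maps
\[
\map((\Phi^GX)_{hQ},E)\to\map_{\Lambda_k}(X_\alpha,\underline E)\xrightarrow{\Phi^{\Lambda_k}}\map(\Phi^{\Lambda_k}X_\alpha,\Phi^{\Lambda_k}\underline E)\to\map(\Phi^{\Lambda_k}X_\alpha,C_t).
\]
Taking the product over $[\alpha]$ and extending scalars to $C_t$ gives a natural transformation $\chi_k$ between exact functors of $X$.

Let $X=\bB H$, and consider the finite groupoid $\mathcal W=\Map(BG,BH)_{hQ}$ over $BQ$. The fibre of $\Map(B\Lambda_k,\mathcal W)\to\Map(B\Lambda_k,BQ)$ at $\alpha$ is $\Map(BG_{\alpha,k},BH)$. Hence
\[
\Map(B\Lambda_k,\mathcal W)\simeq\coprod_{[\alpha]}\Map(BG_{\alpha,k},BH)_{hQ_\alpha}.
\]
Now $X_\alpha$ is the suspension spectrum of a $\Lambda_k$-space whose fixed points form the summand indexed by $\alpha$. On Borel cohomology, $\Phi^{\Lambda_k}$ restricts to these fixed points and then inverts the Euler classes. So $\chi_k$ is the map of Recollection~\ref{characters}(a), which is an equivalence for large $k$.

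Any given $X$ lies in the thick subcategory generated by finitely many $\bB H$, so $\chi_k$ is an equivalence on $X$ for large $k$. Finally, $\Phi^{G_{\alpha,k}}X\simeq\Phi^{G_\alpha}X$ for large $k$ by Lemma~\ref{degree}.
\end{proof}

\begin{Cor}\label{blueshift}
If $\Gamma$ is any admissible profinite group and $n\ge1$, then $\fp(\Gamma,n)\subseteq\fp(\Gamma\rtimes\Z_p,n-1)$ for every action of $\Z_p$.
\end{Cor}

\begin{proof}
We may take $\cF=\cG$. Let $X\in\fp(\Gamma,n)$, and suppose first that $\Gamma=G$ is finite. The action factors through a finite quotient $\alpha\colon\Z_p\to Q$. Apply Theorem~\ref{formula} to $G\rtimes Q$ with $t=n-1$, and put $Y=\Phi^{G\rtimes\Z_p}X$. The left side vanishes, so $\map(Y_{hQ},C_t)=0$. Since $Y_{hQ}$ is $K(t)$-locally dualizable and $C_t\neq0$, the spectrum $Y_{hQ}$ is $K(t)$-acyclic.

The Gysin sequence of the circle bundle $B\Z\to BQ$ shows that $Y_{h\Z}$ is $K(t)$-acyclic as well. A generator of $Q$ acts on $G\rtimes\Z_p$ by an inner automorphism, so its action on $Y$ is homotopic to the identity. Thus $Y_{h\Z}\simeq Y\oplus\Sigma Y$, and $Y$ is $K(t)$-acyclic.

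In general $\Gamma\rtimes\Z_p$ is the inverse limit of the groups $(A/A_d\times G)\rtimes\Z_p$, where $G$ runs over the $\Z_p$-equivariant finite quotients of $U$. For large $d$ we have $X\in\fp(A/A_d\times G,n)$ by Corollary~\ref{dichotomy}(a) and Lemma~\ref{degree}. Apply the finite case and pass to the colimit.
\end{proof}

\section{Compactness of geometric fixed points}

We next prove a converse to Corollary~\ref{blueshift}. A lemma lets us replace $\cB_G$ by the classifying space of a finite group. We continue to assume that $n\ge1$.

\begin{Lem}\label{cover}
Let $\cB$ be a connected $\pi$-finite $2$-type. There is a finite group $Q$ and a map $f\colon BQ\to\cB$ such that $\unit$ is a retract of $f_!\unit$ in local systems of $K(n)$-local $E$-modules on $\cB$.
\end{Lem}

\begin{proof}
Suppose first that $\cB=B^2C$. We may assume that $C$ is a $p$-group. If $C$ is cyclic, then $K(n)_*B^2C$ is finite dimensional, even, and generated as an algebra by the image of the cup product $BC\times BC\to B^2C$; see \cite{RW} and \cite[Section 2]{HL}. A sum of sufficiently many cup products is therefore surjective on $K(n)$-homology. Taking products, we find for any $C$ an abelian group $Q$ and a map $f\colon BQ\to B^2C$ that is surjective on $K(n)$-homology.

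By evenness and Nakayama's lemma, $f$ is also surjective on completed $E$-homology. That is, the counit $f_!\unit\to\unit$ becomes surjective on $\pi_0$ after taking the colimit over $\cB$. This colimit agrees with the limit $\map(\unit,-)$, so the counit has a section.

In general let $q\colon\widetilde\cB\to\cB$ be the universal cover. Choose $BQ\to\widetilde\cB$ as above, and let $F(x)$ be its fibre over $x$. This is the classifying space of a finite group. Let $f\colon\mathcal Y\to\cB$ be the fibration with fibres $\prod_{x\in q^{-1}(b)}F(x)$. Tensor induction along the finite cover $q$ preserves units and retracts, so $\unit$ is a retract of $f_!\unit$. Finally, $q^*\mathcal Y$ fibres over $BQ$ with fibre a finite product of spaces $F(x)$. Hence $q^*\mathcal Y$ is the classifying space of a finite group, and so is $\mathcal Y$.
\end{proof}

\begin{Thm}\label{compact}
Let $G$ be finite, and suppose that $X\in\cK_n$ lies in $\fp(G\rtimes\Z_p,n-1)$ for every action of $\Z_p$ on $G$. Then $Z=L_{T(n)}\Phi^GX$ is compact in $\Fun(\cB_G,\Sp_{T(n)})$.
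\end{Thm}

\begin{proof}
Choose $f\colon BQ\to\cB_G$ as in Lemma~\ref{cover}, and let $t<n$. Each group $G_\alpha$ is obtained from $G$ by $n-t$ successive semidirect products with $\Z_p$. So the hypothesis and Corollary~\ref{blueshift} give $X\in\fp(G_\alpha,t)$, and hence $X\otimes\bB H\in\fp(G_\alpha,t)$ for all $H$. By Theorem~\ref{formula} and Recollection~\ref{characters}(b), the spectra
\begin{equation}\label{acyclic}
\map\big((\Phi^GX\otimes\Phi^G\bB H)_{hQ},E\big)
\end{equation}
are $K(t)$-acyclic.

Put $M=L_{K(n)}(E\otimes Z)$. It is a retract of $f_!f^*M\simeq f_*f^*M$, so $\End_E(M)=\map(Z,M)$ is a retract of $\map(f^*Z,f^*M)$. Moreover $M$ lies in the thick subcategory generated by the local systems
\[
L_{K(n)}(E\otimes\Phi^G\bB H)\simeq\map(\Phi^G\bB H,E),
\]
where the equivalence comes from Recollection~\ref{chromatic}(b). It follows that $\End_E(M)$ lies in the thick subcategory generated by the spectra \eqref{acyclic}. So it is $K(t)$-acyclic.

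By a theorem of Hopkins and Ravenel, the $K(n)$-local sphere lies in the thick subcategory generated by the $K(n)$-local $E$-modules $N$; see \cite[Chapter 8]{Rav} and \cite[Section 10]{Mat}. Each $\map(Z,L_{K(n)}(N\otimes Z))$ is a module over $\End_E(M)$, hence $K(t)$-acyclic. Therefore $\End(L_{K(n)}Z)$ is $K(t)$-acyclic for all $t<n$. The object $Z$ is dualizable, so it is compact by Proposition~\ref{telescope}.
\end{proof}

\begin{Lem}\label{finite}
Let $\mathcal S\subseteq\Epi_\cF$ be a full subcategory with finitely many objects. A functor $Y\colon\mathcal S^\op\to\Sp_{T(n)}$ whose restriction to each $\cB_G$ is compact is itself compact.
\end{Lem}

\begin{proof}
Choose $G$ of least order with $Y(G)\neq0$, and let $Y'$ be the left Kan extension of $Y|_{\cB_G}$. It lies in the thick subcategory generated by $T\otimes e_G$. So it is compact, and its restrictions are compact by Recollection~\ref{chromatic}(b). The cofibre of $Y'\to Y$ vanishes at $G$ and agrees with $Y$ on the other groups of order at most $|G|$. After finitely many such steps we reach zero.
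\end{proof}

\section{Inclusions of primes}

We can now find all primes containing $\fp(\Gamma,n)$. Throughout this section $\Gamma=A\times U$ is an admissible pro-$\cF$ group and $n\ge0$.

\begin{Prop}\label{same}
The primes of height $n$ containing $\fp(\Gamma,n)$ are exactly the $\fp(\Gamma',n)$ with $\Gamma'\preceq\Gamma$.
\end{Prop}

\begin{proof}
These primes contain $\fp(\Gamma,n)$ by Corollary~\ref{dichotomy}(a). Conversely, let $\fq\supseteq\fp(\Gamma,n)$ have height $n$. Then $D(\fq)\subseteq\Quo\Gamma$.

Given $d$, put $\bar A=A/A_d$, and let $Y$ be the left Kan extension of the unit from $\cB_{\bar A}$. Then $T\otimes Y$ is compact, and $Y(G)$ is a sum of copies of the unit, one for each normal subgroup of $G$ with quotient $\bar A$. By \eqref{unique} there is exactly one such subgroup when $G\in\Quo\Gamma$ and $G\gg\bar A$. So the cofibre of $j(T\otimes Y)\to jT$ lies in $\fp(\Gamma,n)$, and hence in $\fq$. As $jT\notin\fq$, we get $Y\notin\cL(\fq)$. Since $Y$ is a colimit of copies of $e_{\bar A}$, this gives $\bar A\in D(\fq)$.

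Thus $\Quo A\subseteq D(\fq)\subseteq\Quo\Gamma$. As $D(\fq)$ is directed and the two factors have coprime orders, $D(\fq)=\Quo(A\times U')$ with $\Quo U'=D(\fq)\cap\Quo U$. Now apply Proposition~\ref{primes}.
\end{proof}

\begin{Prop}\label{lower}
Let $\fq\supseteq\fp(\Gamma,n)$ have height less than $n$. Let $(\Delta_i)_{i\in I}$ list the groups $(A\times G)\rtimes\Z_p$, for all $G\in\Quo U$ and all actions. Then $\fq$ contains $\bigcap_i\fp(\Delta_i,n-1)$.
\end{Prop}

\begin{proof}
Let $X\in\cK_n$ lie in the intersection and have degree at most $d$. The group $\Aut(A)$ is the inverse limit of the finite groups $\Aut(A/A_{d'})$. So we can choose $d'\ge d$ such that $\Aut(A/A_{d'})$ and $\Aut(A)$ have the same image in $\Aut(A/A_d)$. Put $\bar A=A/A_{d'}$.

Consider $G\in\Quo U$ and an action of $\Z_p$ on $\bar A\times G$. It preserves both factors. Since $\Z_p$ is a projective profinite group, the induced action on $A/A_d$ lifts to $A$. Lemma~\ref{degree} gives
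\[
\Phi^{(\bar A\times G)\rtimes\Z_p}X\simeq\Phi^{(A/A_d\times G)\rtimes\Z_p}X\simeq\Phi^{(A\times G)\rtimes\Z_p}X,
\]
and the last term is $K(n-1)$-acyclic. So Theorem~\ref{compact} applies to $X$ at $\bar A\times G$.

Let $\mathcal S$ be the full subcategory on the groups $\bar A\times G$ with $G\in\Quo U$ and $|G|\le d$. Let $Z\in\cD_n$ be the left Kan extension of $\Phi_nX|_{\mathcal S}$. It is compact by Lemma~\ref{finite}. Take $A'\times G\in\Quo\Gamma$ with $A'\gg\bar A$. By \eqref{unique}, the counit $Z\to\Phi_nX$ is given at this group by
\[
\colim_{|G/N|\le d}\Phi_nX(\bar A\times G/N)\longrightarrow\Phi_nX(A'\times G).
\]
This is an equivalence for $\bB H$ with $|H|\le d$, because a homomorphism $A'\times G\to H$ factors through a smallest one of the quotients $\bar A\times G/N$ shown. It is therefore an equivalence for $X$.

It follows that the cofibre of the adjoint map $jZ\to X$ lies in $\fp(\Gamma,n)\subseteq\fq$. Also $jZ\in\langle V_n\rangle\subseteq\fq$, since $\fq$ has height less than $n$. Hence $X\in\fq$.
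\end{proof}

\begin{Cor}\label{step}
Suppose that $\cF$ is nilpotent or that $\Gamma$ is small. Then every prime $\fq\supseteq\fp(\Gamma,n)$ of height less than $n$ contains $\fp(\Gamma'\rtimes\Z_p,n-1)$ for some $\Gamma'\preceq\Gamma$ and some action.
\end{Cor}

\begin{proof}
Put $I_X=\{i\mid X\notin\fp(\Delta_i,n-1)\}$. By Proposition~\ref{lower}, the sets $I_X$ with $X\notin\fq$ are nonempty. They are closed under finite intersections, so they belong to an ultrafilter $\omega$. Then $\fp_\omega=\{X\mid I_X\notin\omega\}$ is a prime of height $n-1$ contained in $\fq$. The set $D(\fp_\omega)$ consists of the groups in $\cF$ that are quotients of $\Delta_i$ for $\omega$-almost all $i$.

Let $\Delta$ be the completion of the ultraproduct $\prod_\omega\Delta_i$ with respect to the subgroups $\prod_\omega N_i$, where the $N_i$ are open normal subgroups of bounded index. Its finite quotients are the groups that are quotients of almost all $\Delta_i$, so $D(\fp_\omega)=\Quo\Delta^\cF$.

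Write $\Delta_i=(A\times G_i)\rtimes\Z_p$. Let $A',U'\le\Delta$ be the closures of the images of $\prod_\omega A$ and $\prod_\omega G_i$. These subgroups are normal, with $\Quo A'\subseteq\Quo A$ and $\Quo U'\subseteq\Quo U$. They therefore generate their direct product, and $\Delta/(A'\times U')\cong\Z_p$. For each $d$, every $\Delta_i$ surjects onto a group $A/A_d\rtimes\Z/p^k$ with $k$ independent of $i$, so $A'\gg A/A_d$. By \eqref{unique} we get $A'/A'_d\cong A/A_d$ for all $d$, and a compactness argument gives $A'\cong A$.

The extension splits because $\Z_p$ is projective, so $\Delta\cong\Gamma'\rtimes\Z_p$ with $\Gamma'\preceq\Gamma$. Under either hypothesis $\Delta^\cF$ is admissible. Hence $\fp_\omega=\fp(\Delta,n-1)$ by Proposition~\ref{primes}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{B}(b), \ref{B}(c) and \ref{C}]
Each move enlarges the prime, by Proposition~\ref{same} and Corollary~\ref{blueshift}. Proposition~\ref{same} and Corollary~\ref{step} show, by induction on the height, that every larger prime is reached in this way. For a finitely generated group the move (Q) does nothing, and (E) preserves finite generation. This proves Theorems~\ref{B}(b) and \ref{C}.

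By Proposition~\ref{radical} and \cite[Theorem 4.10]{Bal}, thick ideals correspond to complements of Thomason subsets, and finitely generated ideals to quasi-compact open subsets. In a spectral space, the former are the constructibly closed sets stable under generization, and the latter are the constructible ones \cite{DST}. The generizations of a prime are the primes containing it. So (c) follows from (a) and (b).
\end{proof}

\part{The limits of the classification}

This part shows that both the nilpotence of the family and the finiteness of the height are needed.

\section{Non-nilpotent families}

In this section we encode tilings of the plane in perfect complexes. Suppose that $\cF$ is not nilpotent, and take a non-nilpotent member of least order. Its proper subgroups and quotients are nilpotent. By Schmidt's theorem \cite[III.5]{Hup} it is $M\rtimes C_q$, where $M$ is a nontrivial irreducible $\F_\ell[C_q]$-module and $\ell\ne q$ are primes.

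\begin{Cons}\label{config}
A \emph{configuration} $\Theta$ is a spanning set of pairwise non-proportional nonzero vectors in an $\F_q$-vector space $W$, each with a weight $m(v)\ge1$. Put
\[
\Gamma(\Theta)=\Big(\prod_{v\in\Theta}M_v^{m(v)}\Big)\rtimes\Hom(W,\F_q),
\]
where the action on $M_v=M$ is through evaluation at $v$. This group embeds in a product of copies of $M\rtimes C_q$, so it is pro-$\cF$.

Let $\Gamma(\Theta)\to\Gamma(\Theta')$ be a surjection, with $\Theta'$ finite. Dividing by the Sylow $\ell$-subgroups gives a linear injection $\iota\colon W'\to W$. The Sylow $\ell$-subgroups are products of simple modules, and $M_v$ determines the line through $v$. So $\iota$ sends each $v'\in\Theta'$ to a multiple of some $v\in\Theta$ with $m(v)\ge m(v')$. If equality always holds, then the kernel of the surjection is the kernel of the projection to the subconfiguration formed by these vectors $v$.
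\end{Cons}

Let $\tau$ be a finite set of Wang tiles, that is, unit squares with coloured edges. A \emph{type} is a vertex, a coloured horizontal edge, a coloured vertical edge, or a tile. Number the types other than the vertex by $1,\dots,N-1$.

Let $L$ be a tiling of the plane or a single closed cell. Take a basis vector $x_i$ for each vertex of $L$, and $y_\sigma$ for each other cell. If $\sigma$ has type $c$ and vertices $i_1,\dots,i_r$ in lexicographic order, assign weights
\[
m(x_i)=2N,\qquad m(y_\sigma)=N+c,\qquad m(y_\sigma+x_{i_1}+\dots+x_{i_s})=N-c\quad(1\le s\le r).
\]
Write $\Gamma(L)$ for the group of this configuration, and $\Gamma(c)$ when $L$ is the closed cell of type $c$.

\begin{Lem}\label{cells}
The open normal subgroups of $\Gamma(L)$ with quotient isomorphic to $\Gamma(c)$ correspond bijectively to the cells of type $c$ in $L$. The kernels of the projections from $\Gamma(c)$ to the groups of its faces are characteristic.
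\end{Lem}

\begin{proof}
Let $\iota$ come from a surjection $\Gamma(L)\to\Gamma(c)$. By the weights, and up to scalars, $\iota$ sends each $x_i$ to some $x_{i'}$ and each $y_\sigma$ to a basis vector. No vector of the configuration involves only two of the $x_i$. So the image of $y_\sigma+x_{i_1}$ shows that $y_\sigma$ goes to some $y_{\sigma'}$. The weights of $y_\sigma$ and $y_\sigma+x_{i_1}$ give opposite inequalities between the types of $\sigma$ and $\sigma'$, so these agree. The remaining vectors show that the vertices correspond in order. Thus $\iota$ is induced, up to scalars, by the inclusion of a closed cell, and it preserves weights. Both claims now follow from Construction~\ref{config}, the second by taking $L=c$.
\end{proof}

For any profinite group $G$, the open normal subgroups with quotient $\Gamma(c)$ are therefore the cells of type $c$ of a square complex $L(G)$. It is finite when $G$ is finite, surjections induce inclusions, and $L(\Gamma(L))=L$.

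Let $F_0,F_h,F_v,F_2$ be the presheaves of vertices, horizontal edges, vertical edges and squares. Their linearizations are finite sums of retracts of the $e_{\Gamma(c)}$, so they belong to $\cK_0$. Let $Y_\tau\in\cK_0$ be the sum of the augmented cellular chain complex
\[
\Q[F_2]\to\Q[F_h]\oplus\Q[F_v]\to\Q[F_0]\to\unit
\]
and the cones of the three maps $\Q[F_h],\Q[F_v],\Q[F_2]\to\Q[F_0]$ that take the lower left vertex.

\begin{Prop}\label{tiles}
We have $Y_\tau(G)\not\simeq0$ for every $G\in\cF$. Moreover $\langle Y_\tau\rangle=\cK_0$ if and only if $\tau$ does not tile the plane.
\end{Prop}

\begin{proof}
If the three cones vanish at a finite group $G$, then $L(G)$ has Euler characteristic zero, so its augmented complex is not acyclic. This proves the first claim. If $L$ is a tiling, then $Y_\tau\in\fp(\Gamma(L),0)$, so $Y_\tau$ generates a proper ideal.

Suppose that there is no tiling. By compactness, some finite square grid cannot be tiled. Consider presheaves of sets with injective structure maps. Call a map of these a \emph{weak equivalence} if its linearization is invertible modulo the localizing ideal generated by $Y_\tau$. A weak equivalence $F\to F'$ remains one after base change along any $F''\to F'$. Indeed, the graph of the latter is a disjoint summand of $F'\times F''$, so the base change is a summand of $F\times F''\to F'\times F''$.

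For a subcomplex $R$ of the grid, let $F_R(G)$ be the set of direction preserving cellular maps $R\to L(G)$. Attaching an edge to $R$ along its initial vertex changes $F_R$ by a weak equivalence. By the two-out-of-three property, so does attaching a square along its left and bottom edges. The grid is built from its lower left corner by such steps, and $F_{\mathrm{grid}}$ is empty. So $\Q[F_0]$ vanishes modulo $Y_\tau$. Then so do the other three linearizations, and finally so does $\unit$. By compactness, $\unit\in\langle Y_\tau\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D} and the rest of Theorem~\ref{A}]
The complex $Y_\tau$ can be computed from $\tau$, and it is undecidable whether $\tau$ tiles the plane \cite{Ber}. This proves Theorem~\ref{D}.

Now choose $\tau$ admitting a tiling $L$. By \cite{Nee}, the object $Y_\tau\oplus\Sigma Y_\tau$ is the rationalization of some $X\in\cK_n$. Then $X\oplus\unit/p$ has the same homological support as $\unit$, but it lies in $\fp(\Gamma(L),0)$. So condition (b) of Theorem~\ref{A} fails.
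\end{proof}

\section{Infinite height}

We end by exhibiting a prime of a new kind. As usual $K(\infty)=H\F_p$.

\begin{Prop}\label{infinite}
If $C_p\in\cF$, then $\cK$ has a prime of infinite height that differs from $\fp(\Gamma,\infty)$ for every profinite group $\Gamma$.
\end{Prop}

\begin{proof}
Let $H$ be the global Eilenberg--Mac Lane spectrum of the constant global functor $\F_p$ \cite[Section 4.4]{Sch}. Then $H^*(\bB G)=\F_p$, and all restriction maps are the identity. So $X\otimes\bB G\to X$ is an $H^*$-isomorphism for the generators $X$, and hence for all $X\in\cK$. The $H^*$-acyclic objects therefore form a thick ideal.

This ideal contains the fibre $Y$ of $\bB C_p\to\unit$, and it contains no nonzero finite spectrum. By \cite[Lemma 2.2]{Bal}, some prime has the same two properties. But $\Sigma^\infty BC_p$ is a retract of $\Phi^\Gamma Y$, so $Y\notin\fp(\Gamma,\infty)$ for every $\Gamma$.
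\end{proof}

\appendix

\section{From $K(n)$-local to telescopic compactness}\label{app}

This appendix supplies the last step of the proof of Theorem~\ref{compact}. The idempotents below are those of Jeff Smith \cite[Appendix C]{Rav}. The idea of using them to turn a bound on dimensions into a vanishing statement is due to Kuhn and Lloyd \cite{KL}.

\begin{Lem}\label{smith}
Let $d\ge1$ and $k=(p-1)d(d+1)/2$. There is an idempotent $e\in\Z_{(p)}[\fS_k]$ and a Young subgroup $\fS_\mu\le\fS_k$ with at most $pd$ factors such that:
\begin{enumerate}
\item $e$ annihilates every $\F_p[\fS_k]$-module of dimension less than $(d/12)^k$;
\item $e$ does not annihilate the module induced from any nonzero $\Z_{(p)}[\fS_\mu]$-module.
\end{enumerate}
\end{Lem}

\begin{proof}
Consider the Young diagram with rows $(p-1)d,(p-1)(d-1),\dots,p-1$. Its hook lengths have the form $pa-s$ with $1\le a\le d$ and $1\le s<p$. Their product $h$ is thus prime to $p$ and at most $(pd)^k$. Let $e$ be the Young symmetrizer divided by $h$, so that $P=\Z_{(p)}[\fS_k]e$ is the Specht module \cite{Jam} and $eM=\Hom(P,M)$.

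The character of $P$ has defect zero, so $P/p$ is simple. Since $k\ge pd^2/4$, its dimension is $k!/h\ge(k/3pd)^k\ge(d/12)^k$. This proves (a).

Fill the diagram with $1,\dots,k$ one antidiagonal at a time, and let $\fS_\mu$ permute the entries within each antidiagonal. There are at most $pd$ antidiagonals, and all tableaux in the resulting orbit are standard. So part of the standard basis of $P$ spans a copy of $\Z_{(p)}[\fS_\mu]$. This submodule splits off over $\Z_{(p)}$, and hence equivariantly, because it is coinduced. Now $e\operatorname{Ind}M=\Hom_{\fS_\mu}(P,M)$ has $M$ as a summand, which proves (b).
\end{proof}

\begin{Prop}\label{telescope}
Let $n\ge1$, let $\cB$ be a connected $\pi$-finite space, and let $Z$ be a dualizable object of $\cC=\Fun(\cB,\Sp_{T(n)})$. If $R=\End(L_{K(n)}Z)$ is $K(t)$-acyclic for all $t<n$, then $Z$ is compact.
\end{Prop}

\begin{proof}
For $Y\in\cC$, write $\dim Y$ for the dimension of the $K(n)$-homology of its fibre.

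\emph{Step 1: a $K(n)$-local equivalence with a compact object.}
The ring $R$ is $T(t)$-acyclic for $t<n$. So if $v$ is a $v_t$-self map of a finite spectrum $V_t$ of type $t$, then a power of $v$ is null on $V_t\otimes L_{K(n)}Z$. Start with the sphere and take cofibres of such powers $n$ times. We obtain $V_n$ such that the compact object $Z_1=V_n\otimes Z$ is $K(n)$-locally equivalent to a finite nonempty sum $Z_2$ of shifts of $Z$.

\emph{Step 2: an approximate lift.}
The $T(n)$- and $K(n)$-localizations agree on $MU$-modules \cite{Hov}. So the object $MU\otimes Z_2$, formed in $\cC$, is $K(n)$-local, and we get a map
\[
Z_1\to L_{K(n)}Z_2\to MU\otimes Z_2.
\]
Let $W_b$ be the $2b$-skeleton of $MU$ in a cell structure with only even cells, and let $r_b$ be its number of cells. As $Z_1$ is compact, our map factors through $W_a\otimes Z_2$ for some $a$. The multiplication of $MU$ now gives maps
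\[
g_b\colon W_b\otimes Z_1\to W_{a+b}\otimes Z_2.
\]
The composite of $g_b$ into $MU\otimes Z_2$ is $K(n)$-locally the tensor product of $W_b\to MU$ with an equivalence. Hence $g_b$ is injective on $K(n)$-homology, and its cofibre $Y_b$ satisfies
\[
\dim Y_b=(r_{a+b}-r_b)\dim Z_2.
\]
The number $r_b$ counts the partitions of size at most $b$, so it is unbounded and grows subexponentially. Thus $\liminf_b r_{a+b}/r_b=1$. We can therefore fix $b$ with $\dim Y_b<d/12$, where $d=\lfloor r_{a+b}/p\rfloor\ge1$.

\emph{Step 3: removing the error.}
Take $k$, $e$ and $\fS_\mu$ from Lemma~\ref{smith}. By part (a) of that lemma, the summand $eY_b^{\otimes k}$ is $K(n)$-acyclic. It is dualizable, so it is zero by Recollection~\ref{chromatic}(a).

Let $\mathcal Q$ be the Verdier quotient of the dualizable objects of $\cC$ by the compact ones. In $\mathcal Q$ we have $Y_b\simeq W_{a+b}\otimes Z_2$, so $e$ acts as zero on $(W_{a+b}\otimes Z_2)^{\otimes k}$. Pass to $MU$-modules in $\operatorname{Ind}(\mathcal Q)$, and let $Z'$ be the image of $Z_2$. There $W_{a+b}$ becomes a sum of at least $pd$ even shifts of the unit. Assign a different one of these summands to each factor of $\fS_\mu$. This exhibits an even shift of $\operatorname{Ind}_{\fS_\mu}^{\fS_k}(Z')^{\otimes k}$ as a $\fS_k$-equivariant summand of $(W_{a+b}\otimes Z')^{\otimes k}$ in the homotopy category.

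Applying Lemma~\ref{smith}(b) to the groups of maps into $(Z')^{\otimes k}$, we find that $(Z')^{\otimes k}=0$. So the ring $\End_{\mathcal Q}(Z_2^{\otimes k})$ is $MU$-acyclic, and hence zero. Since $\mathcal Q$ is rigid, $Z_2$ vanishes in $\mathcal Q$. This means that $Z$ is compact.
\end{proof}

\end{document}
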